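\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cX}{{\cal X}}
\newcommand{\const}{{\rm const}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Periodic orbits close to arbitrary bounded motions and a closing lemma for the $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
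\maketitle

\noindent{\bf Abstract:} {\footnotesize
We prove that Poincar\'e's conjecture on approximation by periodic solutions holds in the spatial $N$-body problem, for all $N\ge3$ and all masses, if two bodies of arbitrarily small mass may be added. Every bounded solution is followed, as closely and as long as one wishes, by the first $N$ bodies of a collision-free periodic solution of the $(N+2)$-body problem. More precisely, a solution can be approximated in this way if and only if it grows at most like $|t|^{2/3}$. No recurrence, near-integrability or non-degeneracy is assumed. The proofs combine control theory, an analysis of close encounters and a fixed point argument.}

\tableofcontents

\section*{Introduction}

Poincar\'e conjectured ([P], Tome 1, ch.~III, no.~36) that every solution of the equations of celestial mechanics can be followed by a periodic one, with an arbitrarily small error and for an arbitrarily long time. Escaping solutions have to be set aside, and the conjecture is usually stated for the bounded ones.

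For Newton's equations the classical evidence is perturbative. Birkhoff and Lewis [BL] found periodic orbits accumulating on elliptic periodic orbits, and Conley and Zehnder [CZ] showed that they accumulate on KAM tori. Berti, Biasco and Valdinoci [BBV] treated lower dimensional elliptic tori, with an application to the planetary three-body problem at small eccentricities and inclinations. See [BC] for more planets and [Y] for centre manifolds of relative equilibria. In the restricted problem, G\'omez and Llibre [GL] proved that the measure of the bounded orbits lying outside the closure of the periodic ones tends to zero with the mass ratio. All these results concern nearly integrable motions. They do not apply to a general bounded motion of, say, three equal masses.

A second line of work allows the system to be perturbed. Pugh and Robinson [PR] close recurrent orbits by $C^2$-small changes of the Hamiltonian. Smooth closing lemmas hold for three dimensional Reeb flows [I] and for Hamiltonian maps of surfaces [AI]. In higher dimension Herman [He] gave a counterexample on a torus; see [Hu] for the present state of the question for Reeb flows. In any case, the perturbed Hamiltonian no longer describes gravitating bodies.

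\smallskip
Here we use a perturbation that stays inside Newton's theory: we add bodies of small mass. We determine exactly which motions become limits of periodic ones. In rough form the results are as follows.

\bigskip
{\bf Closing a motion with two small masses.}

\begin{theorem}\label{rough1}
Every bounded solution of the spatial $N$-body problem, $N\ge3$, with arbitrary masses, is approximated on any given time interval by periodic solutions of the $(N+2)$-body problem in which the two additional masses are arbitrarily small.
\end{theorem}

The periodic solutions are collision-free, and they are periodic in an inertial frame, not merely up to a rotation. Unlike the closing lemmas quoted above, the theorem does not require the solution to be recurrent.

\bigskip
{\bf The motions that can be closed.} Oscillatory and parabolic solutions can be approximated too, and nothing else can.

\begin{theorem}\label{rough2}
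A solution $q(t)$, $t\in\R$, is a limit of periodic solutions with a fixed finite number of additional vanishing masses if and only if $q(t)=O(|t|^{2/3})$ as $t\to\pm\infty$. Two additional masses always suffice.
\end{theorem}

We do not prove the conjecture in its original form, with no additional body, and we do not know whether one additional body is always enough.

\medskip
Several ingredients have a history. A fast particle among Newtonian centres can visit them in a prescribed order: see Knauf [K], and [BM], [Bo] for the shadowing of collision chains. A body shuttling between others also drives Xia's non-collision singularities [X]. Br\"annstr\"om and Gelfreich [BG] (see also [BDG]) showed that a chaotic fast subsystem can steer slow variables along the flows generated by its actions. Our averaged system is of this kind, although the singular encounters require a separate proof. Additional primaries are used to produce rich dynamics in restricted problems in [GM]. We also use the matrix form of Newton's equations [AC], the Meshchersky transformation (see [DGH]), and a controllability argument from [C]. The necessity proof adapts the convex functions of Graf [Gr] and Derezi\'nski [D].

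Section \ref{sec:main} contains the precise statements and a description of the proof. Section \ref{sec:pair} closes the given motion by means of artificial pair forces. Section \ref{sec:sat} adds the first small body. Section \ref{sec:av} introduces the averaged system and makes the closed orbit non-degenerate. Section \ref{sec:mess} adds the second small body and completes the construction. Section \ref{sec:nec} proves the converse. The Appendix contains the estimates for one close encounter.

\bigskip
{\bf Notations:} For $n$ bodies $q_i\in\R^3$ with masses $m_i$, we write $M=\sum m_i$, $r_{ij}=|q_i-q_j|$ and $U=\sum_{i<j}m_im_j/r_{ij}$. A pair $\{i,j\}$ is also denoted by $a$. The linear space of states $z=(q,\dot q)$, modulo common translations of the positions and of the velocities, is $\cZ_n$. We represent states in the barycentric frame, where $K$ is the kinetic energy, $H=K-U$ the energy and $C$ the angular momentum. Gradients refer to the scalar product $\sum m_i\,q_i\cdot q_i'$, so that the Newtonian vector field is $X_H=(\dot q,\nabla U)$. The standard basis of $\R^3$ is $e_1,e_2,e_3$, and superscripts denote the corresponding coordinates.

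\section{The closing theorem}\label{sec:main}

Let $N\ge3$, let $m_1,\dots,m_N>0$, and let $q:\R\to(\R^3)^N$ be a collision-free solution of
$$
\ddot q_i=\sum_{j\ne i}m_j\,\frac{q_j-q_i}{r_{ij}^3}.
$$
Consider the growth condition
\begin{equation}\label{growth}
|q(t)|\le\const\,(1+|t|^{2/3})\qquad\forall\,t\in\R .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{growth} and let $\delta,T>0$. There exists $\mu_0>0$, and for each $\mu\in(0,\mu_0)$ there exists $\mu_0'(\mu)>0$, with the following property. For all $\mu'\in(0,\mu_0'(\mu))$ the $(N+2)$-body problem with masses $m_1,\dots,m_N,\mu,\mu'$ has a collision-free periodic solution $\tilde q$ such that, for $1\le i\le N$,
\begin{itemize}
\item[(i)] $|\tilde q_i(t)-q_i(t)|<\delta$ for all $|t|\le T$;
\item[(ii)] $|\dot{\tilde q}_i(t)-\dot q_i(t)|<\delta$ for $t=0$, and for all $|t|\le T$ outside a set of measure less than $\delta$.
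\end{itemize}
\end{theorem}

\begin{theorem}\label{converse}
Fix $k\ge0$. Suppose that for all $\delta,T>0$ there are $k$ additional masses smaller than $\delta$ and a collision-free periodic solution of the $(N+k)$-body problem satisfying (i). Then \eqref{growth} holds.
\end{theorem}

These two statements contain Theorems \ref{rough1} and \ref{rough2}. Applying Theorem \ref{main} to a finite $\delta/2$-net gives a density statement in which the masses are fixed.

\begin{corollary}
Let ${\cal B}$ be a bounded set of initial data of bounded solutions, and let $\delta>0$. If $\mu$, and then $\mu'$, are small enough, every point of ${\cal B}$ is within $\delta$ of the initial datum of the first $N$ bodies of a periodic solution of the $(N+2)$-body problem.
\end{corollary}

\begin{remark}{\rm
By a theorem of Marchal and Saari [MS], a solution defined for $t\ge0$ satisfies either $|q(t)|/t\to\infty$ or $q_i(t)=A_it+O(t^{2/3})$. Hence \eqref{growth} is equivalent to $q(t)=o(|t|)$: no body escapes with positive speed. We shall not need this fact.}
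\end{remark}

\begin{remark}{\rm
The added bodies are in very special states, and their energies are not small. One stays at distance of order $\mu$ from the first body. The other has speed of order $1/\sqrt{\mu'}$ and makes very close passages, during which it briefly changes the velocity of the body it passes. This is the reason for the exceptional set in (ii).}
\end{remark}

{\bf Idea of the proof of Theorem \ref{main}.}
A body of mass $\e^2$ and speed of order $1/\e$ can be made to travel among the other bodies in any prescribed order. We call it the {\it messenger}. Each trip from one body to another pushes the two apart. As $\e\to0$ we obtain a control system in which arbitrary pair forces are added to gravity, subject to two restrictions. The forces must be repulsive, and their total strength is fixed by the energy left to the messenger.

The first restriction is overcome by a slow change of scale and time. It turns the given solution into a motion under weaker gravity, and condition \eqref{growth} is what allows us to weaken gravity as much as we like. Once the actual attraction is far stronger than the one needed, repulsive controls can act in both directions. We then steer both ends of the motion to the same rigid rotation.

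The second restriction is overcome by the body of mass $\mu$. The pressure of the messenger holds it at distance of order $\mu$ from the first body. Its binding energy is then of order one and serves as a reservoir.

This gives a closed orbit of the control system. We make it non-degenerate by repeating it and appending one turn of the rigid rotation, whose linearization is explicit. Brouwer's theorem then produces a true periodic solution nearby.

\section{Motions under pair forces}\label{sec:pair}

A {\it pair-force motion} of $n$ bodies is a solution of
\begin{equation}\label{pair}
m_i\ddot q_i=\sum_{j\ne i}g_{ij}(t)\,(q_j-q_i),\qquad g_{ij}=g_{ji}\ \mbox{ smooth}.
\end{equation}
It conserves $C$. Newton's law corresponds to $g_{ij}=m_im_j/r_{ij}^3$. In general we put
$$
f_{ij}:=\frac{m_im_j}{r_{ij}^2}-g_{ij}r_{ij},\qquad\mbox{so that}\qquad \ddot q=\nabla U+\sum_af_a\nabla r_a .
$$

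\begin{definition}
A state is {\rm generic} if no three bodies are collinear and $(q_i-q_j)\times(\dot q_i-\dot q_j)\ne0$ for all $i\ne j$. A motion is {\rm generic} if all its states are. A pair-force motion is {\rm sub-Newtonian} if all $f_a$ are positive at all times. It is {\rm balanced with energy} $E$ if $H+\frac12\sum f_ar_a=E$ at all times, that is
\begin{equation}\label{bal}
2K-U-\sum_ag_ar_a^2=2E .
\end{equation}
\end{definition}

Let $x$ be a barycentric configuration with $e_3$ as a principal axis of inertia, and with not all $x_i^3$ equal to zero. Its rigid rotation about $e_3$ with angular velocity $\Omega$ is a pair-force motion, with
\begin{equation}\label{rot}
g_{ij}=\Omega^2m_im_j\Big(\frac1M+\frac{x_i^3x_j^3}{\sum_lm_l(x_l^3)^2}\Big).
\end{equation}
Indeed the right hand side of \eqref{pair} is then $-\Omega^2m_i(x_i-x_i^3e_3)$. We always use these coefficients for rigid rotations. Since
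$$
\frac12\frac{d^2}{dt^2}\sum_im_i|q_i|^2=2K-\sum_ag_ar_a^2,
$$
a rigid rotation is balanced with energy $-U(x)/2$.

\subsection{Two technical Lemmata}

Let $n=N$ and $p=N-1$. Choose a basis of $\{u\in\R^N:\sum m_iu_i=0\}$ which is orthonormal for $\sum m_iu_iu_i'$. Expanding the three coordinates of a configuration in this basis gives a $3\times p$ matrix $X$. Equation \eqref{pair} becomes
$$
\ddot X=-X\,G(t),
$$
where $G$ is the matrix of the quadratic form $\sum_{i<j}g_{ij}(u_i-u_j)^2$. The map $g\mapsto G$ is a linear bijection onto the symmetric matrices.

A state is a $3\times2p$ matrix $Z=(X,\dot X)$. It evolves by $Z(t)=Z(t_0)\Phi(t)$, with $\Phi(t)\in{\rm Sp}(2p,\R)$. The components of $C$ are the symplectic products of the rows of $Z$. Let $\cL$ be the manifold of states of rank three with a given value of $C$. Its tangent space is $\ker dC$. By Witt's extension theorem, ${\rm Sp}(2p,\R)$ acts transitively on $\cL$.

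We call $G(t)$, or the corresponding motion, {\it regular} if on some subinterval $G$ is constant with distinct positive eigenvalues.

\begin{lemma}\label{onto}
Let $G$ be regular on $[t_0,t_1]$ and let $Z(t_0)\in\cL$. The derivative of $Z(t_1)$ with respect to smooth variations of $G$, compactly supported in any given open part of that subinterval, is onto $\ker dC$.
\end{lemma}

\pf
It suffices to prove the same for $\Phi(t_1)\in{\rm Sp}(2p,\R)$. Identify the Lie algebra with the quadratic forms on $\R^{2p}$. Let $u(t)$ be the solution of $\ddot u=-uG$, viewed as a linear function of its initial datum. By variation of constants, the range of the derivative is spanned by the forms $u_\alpha(t)u_\beta(t)$, with $t$ in the given open set.

There we may assume $G={\rm diag}(\omega_\alpha^2)$. Then $u_\alpha(t)=A_\alpha e^{i\omega_\alpha t}+\bar A_\alpha e^{-i\omega_\alpha t}$, where the $A_\alpha,\bar A_\alpha$ are a basis of the complex linear forms. For $\alpha\ne\beta$ the four frequencies $\pm\omega_\alpha\pm\omega_\beta$ are distinct. For $\alpha=\beta$ so are $0,\pm2\omega_\alpha$. Hence the span contains all products of two basis elements.
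\qed

\begin{lemma}\label{steer}
Any two generic states $Z_0,Z_1\in\cL$ are joined by a generic regular pair-force motion. The germs of $G$ at the two ends can be prescribed.
\end{lemma}

\pf
On a short interval choose a regular $G$ with the prescribed initial germ, bounded independently of the length of the interval. The motion starting at $Z_0$ stays generic. Vary $G$ on one half of the subinterval where it is constant. By Lemma \ref{onto}, we reach all points of an open set $O_0\subset\cL$ by generic regular motions, and their coefficients have the same final germ. In the same way $Z_1$ is reached from all points of an open set $O_1\subset\cL$.

The closure of the set of matrices $\Phi$ obtained from piecewise constant $G$, in arbitrary time, is a semigroup. It contains all shears $(X,\dot X)\mapsto(X,\dot X-XS)$ with $S$ symmetric: take $G=S/\tau$ for a time $\tau\to0$. It also contains the periodic group given by $G={\bf 1}$. These matrices and their inverses, which are among them, generate ${\rm Sp}(2p,\R)$. So some piecewise constant $G$ sends a nonempty open subset of $O_0$ into $O_1$. After an $L^1$-small change, $G$ is smooth and fits smoothly with the two short pieces.

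It remains to make this middle piece generic. A state $Z$ is non-generic exactly when $Zw=0$ for a unit vector $w$ in one of finitely many two-planes of $\R^{2p}$. By transitivity, for fixed $t$ and $w$ the map $Z\mapsto Z\Phi(t)w$ is a submersion from $\cL$ to $\R^3$. The pairs $(t,w)$ form a two dimensional set. Hence the set of $(Z,t,w)$ with $Z\Phi(t)w=0$ has dimension $\dim\cL-1$, and its projection to $\cL$ has measure zero. We choose the starting point in $O_0$ outside this projection.
\qed

\subsection{A closed sub-Newtonian motion}

We call a barycentric configuration $x$ of $N$ bodies {\it standard} if it lies in the plane of $e_1,e_3$, no three bodies are collinear, the $x_i^1$ are distinct, and
$$
\sum m_ix_i^1x_i^3=0,\qquad\sum m_i(x_i^1)^2>\sum m_i(x_i^3)^2 .
$$
Such configurations exist: given one with the first three properties, replace $x_i^3$ by a small multiple of $x_i^3-\const\,x_i^1$. The principal moments satisfy $I_1<I_3<I_2$. For $\Omega>0$ the rigid rotation of $x$ about $e_3$ is generic and has rank three.

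\begin{proposition}\label{loop}
Assume \eqref{growth} and let $\delta,T>0$. After a translation and a rotation of the axes, there is a generic, regular, sub-Newtonian motion $Q$ of $N$ bodies, defined on an interval $[t_0,t_1]$ containing $[-T,T]$ in its interior, such that
\begin{itemize}
\item[(a)] $Q$ is $\delta$-close to $q$ in $C^1([-T,T])$;
\item[(b)] $Q$ has the same state $z_*$ at $t_0$ and $t_1$. Near these times it is the rigid rotation of a standard configuration, with angular velocity $\Omega_*>0$.
\end{itemize}
\end{proposition}

\pf
By \eqref{growth} the barycentre of $q$ is at rest, and we put it at the origin. We may assume $T\ge1$. In this proof the original time is called $\tau$, and primes denote $d/d\tau$.

{\it Step 1.} Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a small $\delta_1>0$ and for $\Lambda\ge1$ put
$$
u(\tau):=\delta_1+(1-\delta_1)\,\chi\big(\Lambda^{-1}\log(|\tau|/T)\big).
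$$
Then $u=\delta_1$ on $[-T,T]$, and $u=1$ for $|\tau|\ge\tau_*:=Te^\Lambda$. For $|\tau|\ge T$ we have $|u''|\le\const/(\Lambda\tau^2)$, while \eqref{growth} gives $r_{ij}^3\le\const\,\tau^2$. So we can fix $\Lambda$ so large that
\begin{equation}\label{slack}
u+u''\,r_{ij}^3/M>0\qquad\mbox{for all $i\ne j$ and }|\tau|\le\tau_* .
\end{equation}

{\it Step 2.} The non-generic states lie in finitely many submanifolds of codimension at least two. Hence almost every initial datum near that of $q$ gives a Newtonian solution which is generic on $[-\tau_*,\tau_*]$, has rank three and has $C\ne0$. We replace $q$ by such a solution, so close that \eqref{slack} persists, and we choose $e_3$ along $C$.

Take the rigid rotation of a standard configuration with this value of $C$. By Lemma \ref{steer} we extend $q|_{[-\tau_*,\tau_*]}$ on both sides to a generic regular pair-force motion $\hat q$ which begins and ends with this rotation, at the same state. Call its coefficients $\hat g_{ij}$ and its mutual distances $\hat r_{ij}$.

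{\it Step 3.} For $0<b_0<1/2$ put
$$
b:=1-(1-b_0)u>0,\qquad Q(t):=\hat q(\tau)/b(\tau),\qquad dt=d\tau/b^2,
$$
with $t=0$ at $\tau=0$. Then $\dot Q=b\hat q'-b'\hat q$ and $\ddot Q=b^3\hat q''-b^2b''\hat q$. Since $-m_iQ_i=\sum_jm_im_j(Q_j-Q_i)/M$, the path $Q$ is a pair-force motion with $g_{ij}=b^4\hat g_{ij}+b^3b''m_im_j/M$. Thus
$$
\frac{g_{ij}\,|Q_i-Q_j|^3}{m_im_j}=b\,\frac{\hat g_{ij}\hat r_{ij}^3}{m_im_j}+b''\,\frac{\hat r_{ij}^3}{M}.
$$
For $|\tau|\le\tau_*$ this equals $1-(1-b_0)(u+u''\hat r_{ij}^3/M)$, which is less than $1$ by \eqref{slack}. For $|\tau|\ge\tau_*$ we have $b=b_0$, and it is less than $1$ if $b_0$ is small. So $Q$ is sub-Newtonian.

The transformation preserves collinearity and the vectors $(q_i-q_j)\times(\dot q_i-\dot q_j)$, so $Q$ is generic. For $|\tau|\ge\tau_*$ it is a constant rescaling, which gives regularity and (b). For $|t|\le T$ we have $Q(t)=\hat q(b^2t)/b$ with a constant $b\in(1-\delta_1,1)$. This gives (a) if $\delta_1$ is small.
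\qed

\section{The first small body}\label{sec:sat}

The motion $Q$ is in general not balanced. We correct this with a body of mass $m_n=\mu$, where from now on $n=N+1$.

\begin{proposition}\label{sat}
Let $Q$ be as in Proposition \ref{loop}. For small $\mu>0$ there is a non-coplanar barycentric configuration $x^\mu$ of $n$ bodies, having $e_3$ as the principal axis of strictly intermediate moment, such that the following holds for $(\mu,\Omega)$ close to $(0,\Omega_*)$.
\begin{itemize}
\item[(a)] The rigid rotation of $x^\mu$ with angular velocity $\Omega$ is generic and sub-Newtonian. Let $z^{\mu,\Omega}$ be its initial state.
\item[(b)] There is a generic sub-Newtonian motion on $[t_0,t_1]$, balanced with energy $E(\mu):=-U(x^\mu)/2$, which starts and ends at $z^{\mu,\Omega}$. Its first $N$ components tend to $Q$ in $C^1$ as $(\mu,\Omega)\to(0,\Omega_*)$.
\end{itemize}
\end{proposition}

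\pf
The new body will be at $q_n=q_1+\mu y(t)$. A subscript $N$ marks quantities computed for the first $N$ bodies only.

{\it Step 1: the reference position.} Choose $E_0$ so negative that
\begin{equation}\label{rho}
\frac{m_1}{\rho(t)}:=2K_N-U_N-\sum_{i<j\le N}g_{ij}r_{ij}^2-2E_0
\end{equation}
is positive along $Q$. Near $t_0$ and $t_1$ it has the constant value $-U_N(Q(t_0))-2E_0$.

Let $w(t)$ be the unit normal to the triangle $Q_1Q_2Q_3$. Near $t_0$ and $t_1$ we have $\dot w\ne0$, and $w$ is not parallel to any $Q_j-Q_1$. Failure of either property has codimension two. So after a small perturbation of $w$ away from the ends, both hold on $[t_0,t_1]$, and $w$ is still transversal to the triangle. Put $y_0:=\rho w$.

{\it Step 2: the rigid rotation.} Add to the configuration $Q(t_0)$ the body at $Q_1(t_0)+\mu y_0(t_0)$. Recentre, and apply a rotation close to the identity so that the intermediate axis is again $e_3$. Since this axis is simple, the resulting configuration $x^\mu$ depends smoothly on $\mu$. It is non-coplanar for $\mu>0$. The function $E(\mu)$ is smooth up to $\mu=0$, and $E(0)=E_0$.

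Consider the ratios $g_{ij}r_{ij}^3/(m_im_j)$ given by \eqref{rot}, as $(\mu,\Omega)\to(0,\Omega_*)$. For $i,j\le N$ they tend to those of $Q$. For the pair $\{j,n\}$, $j\ge2$, the ratio tends to that of the pair $\{j,1\}$. For $\{1,n\}$ it is $O(\mu^3)$. So the rotation is sub-Newtonian. It is generic because $y_0(t_0)$ is parallel to $e_2$. This proves (a).

{\it Step 3: a feedback law.} We prescribe a function $y(t)$ near $y_0$, and coefficients $g_{ij}(t)$ near those of $Q$ for $i<j\le N$, $\{i,j\}\ne\{2,3\}$. We call these the {\it inputs}. The remaining coefficients will be functions of the state. Put
$$
g_{1n}=\mu k_1,\qquad g_{jn}=\mu\Big(\frac{g_{1j}}{m_1}+\mu k_j\Big)\quad(2\le j\le N),\qquad k_j=0\quad(j\ge4).
$$
Subtract the equation \eqref{pair} for $\ddot q_1$ from the one for $\ddot q_n$. We find that $q_n=q_1+\mu y$ is a solution exactly when
$$
\ddot y=k_2(q_2-q_n)+k_3(q_3-q_n)-\Big[\Big(1+\frac\mu{m_1}\Big)k_1+\sum_{j=2}^N\frac{g_{1j}}{m_1}\Big]y .
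$$
The three vectors on the right are independent. So this determines $k_1,k_2,k_3$ smoothly, up to $\mu=0$. The balance equation \eqref{bal} reads
\begin{equation}\label{bal2}
2K_N-U_N-\frac{m_1}{|y|}-\sum_{i<j\le N}g_{ij}r_{ij}^2+O(\mu)=2E(\mu).
\end{equation}
The term $O(\mu)$ is smooth and does not contain $g_{23}$. We use \eqref{bal2} to define $g_{23}$.

The equations of the first $N$ bodies are now an ordinary differential equation for their state $z\in\cZ_N$, which depends smoothly on the inputs and on $\mu\ge0$. For $\mu>0$ its solutions give balanced motions of $n$ bodies. For $\mu=0$ and the reference inputs, $Q$ is a solution, by \eqref{rho}.

{\it Step 4: closing up.} Let $\mu=0$. The derivative of $z(t_1)$ with respect to compactly supported variations of the inputs has range $\ker dC(z_*)$. Indeed, by Lemma \ref{onto} this is true for free variations of all the $g_{ij}$. By the linearization of \eqref{bal2}, each free variation is produced by a suitable smooth variation of $|y|$. The latter can be approximated in $L^1$ by compactly supported ones, so the range is a dense subspace of $\ker dC(z_*)$.

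Choose a family of such variations, with parameter $\xi\in\R^{6N-9}$, for which this derivative is an isomorphism onto $\ker dC(z_*)$. Add to $y$ a correction, smooth in $(\mu,\Omega)$ and zero at $(0,\Omega_*)$, so that at both $t_0$ and $t_1$ the pair $(y,\dot y)$ has the value it has in $z^{\mu,\Omega}$. Start from $z^{\mu,\Omega}$.

Let $\cN$ be a complement of $\ker dC(z_*)$. The implicit function theorem gives a small $\xi(\mu,\Omega)$ such that $z(t_1)-z(t_0)\in\cN$. For the given $(y,\dot y)$, the angular momentum of the $n$ bodies is a function $C(z)+O(\mu)$ of $z$, with error small in $C^1$. It is therefore locally injective along $\cN$. Since it is conserved, $z(t_1)=z(t_0)$.

This motion is sub-Newtonian, because the ratios $g_{ij}r_{ij}^3/(m_im_j)$ have the limits described in Step 2. It is generic because $Q$ is, because $y_0\times\dot y_0\ne0$, and because $y_0$ is never parallel to $Q_j-Q_1$.
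\qed

\section{The averaged system}\label{sec:av}

Fix $n$ masses and a number $E$. On the collision-free states with $H<E$ define
$$
c(z):=\sqrt{2(E-H(z))},\qquad Y_a:=\frac{r_a}{c}\,X_H+c\,(0,\nabla r_a).
$$
The field $Y_a$ is Hamiltonian, with Hamiltonian $-c\,r_a$. It commutes with rotations and preserves $C$.

A {\it schedule} is a family of piecewise smooth functions $\theta_a\ge0$ on an interval $[0,S]$, with $\sum_a\theta_a=1$. The {\it averaged system}, together with the physical time $t$, is
\begin{equation}\label{avg}
\frac{dz}{ds}=\sum_a\theta_a(s)\,Y_a(z),\qquad\frac{dt}{ds}=\sum_a\theta_a(s)\,\frac{r_a}{c}.
\end{equation}
A sub-Newtonian motion which is balanced with energy $E$ satisfies $c^2=\sum f_ar_a$. Substitution shows that it solves \eqref{avg}, with
\begin{equation}\label{conv}
\theta_a=\frac{f_a}{\sum_{a'}f_{a'}},\qquad\frac{ds}{dt}=\frac1c\sum_af_a .
\end{equation}

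Let $\varphi$ be the time $S$ map of \eqref{avg}. A {\it closed orbit} is a solution $\zeta$ with $\zeta(S)=\zeta(0)$, and its {\it monodromy} is $D\varphi(\zeta(0))$. For a non-collinear configuration, the rotations give three independent fixed vectors of the monodromy. We call the orbit {\it non-degenerate} if these span the space of fixed vectors.

\begin{lemma}\label{rigid}
Let $x$ be a non-coplanar barycentric configuration with principal axes $e_1,e_2,e_3$, up to a rotation about $e_3$, and moments $I_1<I_3<I_2$. Assume that its rigid rotation with angular velocity $\Omega_1$ is sub-Newtonian, and let $E=-U(x)/2$. Then for all $\Omega\in(0,\Omega_1)$ outside a discrete set, one full turn with angular velocity $\Omega$ is a non-degenerate closed orbit.
\end{lemma}

\pf
We rotate about $e:=e_3$ so that $e_1,e_2$ are principal axes. By \eqref{rot}, each $f_a$ is an affine function of $\Omega^2$, equal to $m_im_j/r_a^2$ at $\Omega=0$. So it is positive on $[0,\Omega_1]$.

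Put $L(q):=\sum f_ar_a(q)$, with these constants $f_a$, and $c_0:=\sqrt{L(x)}$. Write $v$ for $\dot q$. Rescale $s$ by a constant so that it equals $t$ along the rotation. Then \eqref{avg} becomes
$$
\frac{dq}{ds}=\beta v,\qquad\frac{dv}{ds}=\beta\nabla U+\frac c{c_0}\nabla L,\qquad\beta:=\frac L{c\,c_0}.
$$
In the frame rotating with angular velocity $\Omega$, the state $(x,\Omega e\times x)$ is an equilibrium, and there $c=c_0$, $\beta=1$. Let $\cA(\Omega)$ be the linearization, which is analytic on $[0,\Omega_1)$.

The monodromy is $P=\exp(2\pi\cA(\Omega)/\Omega)$. Over the complex numbers,
$$
\ker(P-{\bf 1})=\bigoplus_{k\in\Z}\ker(\cA(\Omega)-ik\Omega).
$$
Non-degeneracy means that some minor of $P-{\bf 1}$ of corank three is non-zero. These minors are analytic in $\Omega\in(0,\Omega_1)$. So it is enough to find one $\Omega$ for which the sum has dimension at most three.

{\it Step 1: $\Omega=0$.} Here $\nabla L=-\nabla U$ at $x$, and $c_0^2=U$. The variations of $c$ and $\beta$ are $\delta c/c_0=\delta U/U$ and $\delta\beta=-2\,\delta U/U$. The linearized system is therefore $d^2\delta q/ds^2=-\cK\,\delta q$, where $\cK$ is the symmetric operator of the quadratic form
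$$
-D^2(U+L)+3\,\frac{dU^2}{U}=-2\sum_{i<j}\frac{m_im_j}{r_{ij}^3}\,dr_{ij}^2+3\,\frac{dU^2}{U}.
$$
Put $\gamma_a=dr_a(\delta q)/r_a$. Let $\bar\gamma$ be the mean of the $\gamma_a$ with the weights $w_a=m_im_j/(r_aU)$, whose sum is one. The form equals
$$
U\Big[\bar\gamma^2-2\sum_aw_a(\gamma_a-\bar\gamma)^2\Big].
$$
The vector $\delta q=x$ gives $\gamma_a\equiv1$. It is orthogonal, for this form, to the hyperplane $\bar\gamma=0$, on which the form is non-positive. Since $x$ is non-coplanar, all $\gamma_a$ vanish only for the infinitesimal rotations $\delta q=\vartheta\times x$.

Hence $\ker\cK$ consists of the rotations, $\cK$ has one simple positive eigenvalue $\omega_0^2$, and its other eigenvalues are negative. The non-zero eigenvalues of $\cA(0)$ are real, except for the simple pair $\pm i\omega_0$.

{\it Step 2: small eigenvalues.} Let $(\delta q,\delta v)$ be an eigenvector of $\cA(\Omega)$ with eigenvalue $\lambda=ik\Omega$, and suppose that $h:=|\lambda|+\Omega$ is small. Write $\delta q=\vartheta\times x+\sigma$, with $\sigma$ orthogonal to the rotations. The linearized equations are
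\begin{align*}
(\lambda+\Omega e\times)\,\delta q&=\delta v+\Omega\,\delta\beta\;e\times x,&\delta\beta&=O(|\sigma|+\Omega|\delta v|),\\
(\lambda+\Omega e\times)\,\delta v&=-\cK\,\delta q+O(\Omega|\delta v|+\Omega^2|\delta q|).
\end{align*}
The first gives $\delta v=O(h|\delta q|)$. The second then gives $\sigma=O(h^2|\delta q|)$. So the eigenvector is determined by $\vartheta$, and
$$
\delta v=(\lambda+\Omega e\times)(\vartheta\times x)+O(h^3|\vartheta|).
$$
Let ${\bf I}={\rm diag}(I_1,I_2,I_3)$. Substituting in $\delta C=\sum m_i(\delta q_i\times v_i+x_i\times\delta v_i)$ and using the Jacobi identity, we get
$$
\frac{\delta C}{\Omega}=N_k\vartheta+O\big((1+|k|)h^2|\vartheta|\big),\qquad N_k\vartheta:=ik\,{\bf I}\vartheta+({\bf I}-I_3)(e\times\vartheta).
$$
The matrix $N_k$ multiplies the third component by $ikI_3$. On the first two components its determinant is
$$
-k^2I_1I_2+(I_1-I_3)(I_2-I_3)<0 .
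$$
Thus $|N_k\vartheta|\ge\const\,(1+|k|)|\vartheta|$ for $k\ne0$.

Conservation of $C$, read in the rotating frame, gives $(ik+e\times)\,\delta C=0$. Hence there is $h_0>0$ such that, for $h\le h_0$:
\begin{itemize}
\item if $|k|\ge2$, then $\delta C=0$ and the eigenspace is trivial;
\item if $k=\pm1$, then $\delta C$ lies in a complex line and determines the eigenvector, so the eigenspace has dimension at most one;
\item if $k=0$, then $\delta C$ is parallel to $e$, so $\vartheta^1,\vartheta^2=O(h^2|\vartheta|)$ and $\vartheta^3$ determines the eigenvector. Again the dimension is at most one.
\end{itemize}

{\it Step 3: the other eigenvalues.} By Step 1, for small $\Omega$ the only eigenvalues with $|\lambda|\ge h_0/2$ that can be purely imaginary are the continuations $\lambda(\Omega)$, $\overline{\lambda(\Omega)}$ of $\pm i\omega_0$. The function ${\rm Im}\,\lambda(\Omega)/\Omega$ is continuous and unbounded as $\Omega\to0$. We choose a small $\Omega$ at which it is not an integer.
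\qed

\begin{proposition}\label{nondeg}
In the setting of Proposition \ref{sat}, fix a small $\mu>0$. There are values of $\Omega$ arbitrarily close to $\Omega_*$ for which the averaged system with energy $E(\mu)$ has, for a suitable schedule, a generic non-degenerate closed orbit that begins with the motion of Proposition \ref{sat}(b).
\end{proposition}

\pf
Apply Lemma \ref{rigid} to $x^\mu$, with $\Omega_1$ slightly larger than $\Omega_*$, and take $\Omega$ outside the exceptional set. Through \eqref{conv} we have two closed orbits based at $z^{\mu,\Omega}$, with the same energy. One is the turn of the rigid rotation, with monodromy $P$. The other is the motion of Proposition \ref{sat}(b), with monodromy $\Gamma$.

Concatenating the schedules, we run $k$ times through the second orbit and then once through the first. This is a closed orbit with monodromy $P\Gamma^k$. Some minor of $P\Gamma^k-{\bf 1}$ of corank three is non-zero for $k=0$. Since $\Gamma$ is invertible, this minor is, for $k\ge0$, a linear combination of sequences $k^l\lambda^k$ with $\lambda\ne0$. If it vanished for all $k\ge1$, it would vanish for $k=0$. So it is non-zero for some $k\ge1$.
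\qed

\section{The second small body}\label{sec:mess}

\begin{theorem}\label{shadow}
Let $n\ge3$, and let $\zeta$ be a generic non-degenerate closed orbit of \eqref{avg}. For every small $\e>0$, the $(n+1)$-body problem with additional mass $\e^2$ has a collision-free periodic solution with the following properties as $\e\to0$.

The positions of the first $n$ bodies at time $t(s)$ converge to those of $\zeta(s)$, uniformly in $s\in[0,S]$. The same holds for the velocities, outside $O(1/\e)$ time intervals of length $O(\e^{3/2})$.
\end{theorem}

We denote by $x$ the position of the messenger. All estimates are uniform in a small compact neighbourhood of $\zeta$, consisting of generic states with $H<E$.

\subsection{Close encounters}

To describe an encounter with body $j$, put $y=x-q_j$, $v=\dot y$ and $\kappa=m_j+\e^2$. Let $z\in\cZ_n$ be the state of the $n$ bodies in which body $j$ is replaced by the barycentre of body $j$ and the messenger. Then $(z,y,v)$ are linear coordinates on $\cZ_{n+1}$. While $y$ is bounded and the messenger stays away from the other bodies,
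\begin{equation}\label{eqs}
\dot z=X_H(z)+O(\e^2),\qquad\dot v=-\kappa\frac y{|y|^3}+O(|y|).
\end{equation}
The total energy and angular momentum are
\begin{equation}\label{ints}
H(z)+\frac{\e^2m_j}\kappa\Big(\frac{|v|^2}2-\frac\kappa{|y|}\Big)+O(\e^2),\qquad C(z)+\frac{\e^2m_j}\kappa\,y\times v+O(\e^2).
\end{equation}
The errors in \eqref{ints} are functions of $(z,y)$ and are $O(\e^2)$ in $C^1$.

Let $V>0$, and let $u^-,u^+$ be unit vectors with $u^+\ne\pm u^-$. There is a unique collision-free Kepler hyperbola with incoming velocity $Vu^-$ and outgoing velocity $Vu^+$. Its angular momentum and Laplace vector are
\begin{equation}\label{kepler}
\ell:=y\times v=\frac\kappa V\,\frac{u^-\times u^+}{1-u^-\cdot u^+},\qquad A:=v\times\ell-\kappa\frac y{|y|}=Vu^+\times\ell-\kappa u^+ .
\end{equation}
We always have $|u^+-u^-|\ge\const>0$. In this range $\ell$, and the position of the pericentre (which is $V^{-2}$ times a function of $u^\pm$), are smooth even across $u^+=-u^-$.

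The {\it encounter state with data} $(z,u^-,u^+)$ is the state in which $(y,v)$ is the pericentre state of this hyperbola and $V$ is chosen so that the total energy is $E$. By \eqref{ints} and the implicit function theorem, $\e V=c(z)+O(\e^2)$ in $C^1$.

\begin{lemma}\label{enc}
Start at $t=0$ from an encounter state. Assume that the segment of length $r_0$ issuing from body $j$ in the direction $u^+$ stays away from the other bodies. For small $\e$ the solution is collision-free for $0\le t\le r_0/V$, and
$$
z(t)=z(0)+tX_H(z(0))+O(\e^2).
$$
The distance $|y|$ increases and reaches $\sqrt\e$ in a time $O(\e^{3/2})$. From then on
$$
v=Vu^++O(\sqrt\e),\qquad y=Vt'u^++O(\e^{3/2}),\qquad t'=t+O(\e^{3/2}).
$$
The estimates are uniform as $u^++u^-\to0$. They also hold for negative times with $u^-$ in place of $u^+$, the segment being taken in the direction $-u^-$.
\end{lemma}

The proof is in the Appendix.

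\subsection{The pseudo periodic solutions}

{\bf The itinerary.} Let $\bar k$ be the integer part of $S/\e$. We choose bodies $j_0,j_1,\dots,j_{\bar k}=j_0$, with $j_{k+1}\ne j_k$, such that the pairs $a_k=\{j_k,j_{k+1}\}$ satisfy
\begin{equation}\label{freq}
\e\,\sharp\{l<k:\ a_l=a\}=\int_0^{k\e}\theta_a(s)\,ds+O(\sqrt\e)\qquad\mbox{for all $a$ and $k$}.
\end{equation}
To do so, divide the steps into blocks of length about $\e^{-1/2}$. In each block go back and forth along each pair the appropriate number of times. A bounded number of steps per block suffices to pass between pairs and to close the walk.

Consider a recursion
\begin{equation}\label{euler}
z_{k+1}=z_k+\e Y_{a_k}(z_k)+\e R_k,\qquad R_k=O(\sqrt\e).
\end{equation}
By \eqref{freq} and summation by parts, solutions of \eqref{avg} satisfy the summed form of \eqref{euler} up to an error $o(1)$. By Gronwall's inequality, $z_k$ is therefore $o(1)$-close to the solution of \eqref{avg} starting at $z_0$, evaluated at $s=k\e$. This is uniform in $k$, in the $R_k$, and in $z_0$ near $\zeta(0)$.

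\medskip
{\bf The unknowns.} The $k$-th {\it leg} goes from body $i=j_k$ to body $j=j_{k+1}$. For this leg and a state $z$, put
$$
d=q_j-q_i,\qquad r=|d|,\qquad\hat d=d/r,\qquad\nu=\dot d-(\dot d\cdot\hat d)\,\hat d .
$$
By genericity $|\nu|$ is bounded below. Let $F_k$ be the plane orthogonal to $\hat d(\zeta(k\e))$, and $\Pi_k$ the orthogonal projection onto it. Fix a small $\varrho>0$. For $z$ within $2\varrho$ of $\zeta(k\e)$, the map $\Pi_k:\hat d(z)^\perp\to F_k$ is invertible, and we write $\hat\alpha$ for the preimage of $\alpha\in F_k$.

Let $\cS$ be a complement of $\ker(D\varphi(\zeta(0))-{\bf 1})$. Let $B:=1+\max_a\sup|Y_a|$. The unknowns are $z_0,\dots,z_{\bar k}\in\cZ_n$ and $\alpha_k,\beta_k\in F_k$ for $0\le k<\bar k$. They range in the nonempty compact convex set $\cX$ defined by
\begin{gather*}
z_0-\zeta(0)\in\cS,\qquad|z_0-\zeta(0)|\le\varrho_0,\qquad|z_k-\zeta(k\e)|\le\varrho,\\
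|z_{k+1}-z_k|\le B\e,\qquad|\alpha_k|,\,|\beta_k|\le\e^{1/4}.
\end{gather*}
The constant $\varrho_0\ll\varrho$ will be fixed later.

For $0\le k\le\bar k$, the $k$-th encounter is with body $j_k$ and has data $(z_k,u_k^-,u_k^+)$. Here $u_k^\pm$ are the unit vectors in the directions
\begin{align*}
u_k^+&:\quad\hat d+\frac\e c\,(\nu+\hat\alpha_k)&&\mbox{(quantities of leg $k$, at $z_k$)},\\
u_k^-&:\quad\hat d+\frac\e c\,(-\nu+\hat\beta_{k-1})&&\mbox{(quantities of leg $k-1$, at $z_k$)}.
\end{align*}
The indices of the legs are taken modulo $\bar k$.

These data are admissible. If $j_{k-1}\ne j_{k+1}$, then $u_k^\pm$ are uniformly non-parallel, since no three bodies are collinear. If $j_{k-1}=j_{k+1}$, the two legs have opposite $\hat d$ and opposite $\nu$. Then $u_k^+-u_k^-$ is close to $2\hat d$, and
$$
u_k^++u_k^-=\frac\e c\,\big(2\nu+O(\e^{1/4})\big)\ne0 .
$$
This is what excludes collisions when the messenger turns back.

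\medskip
{\bf Matching.} We follow the solution forward from encounter $k$, and backward from encounter $k+1$, until the two branches reach the section $\Sigma_k=\{|x-q_i|=|x-q_j|\}$.

\begin{lemma}\label{match}
For small $\e$ there are continuous functions $R_k,R_k',R_k''$ on $\cX$, of size $O(\sqrt\e)$, such that the two branches reach $\Sigma_k$ at the same state if and only if
\begin{equation}\label{system}
z_{k+1}=z_k+\e Y_{a_k}(z_k)+\e R_k,\qquad\alpha_k=R_k',\qquad\beta_k=R_k''.
\end{equation}
Their total duration is $\e r/c+O(\e^{3/2})$.
\end{lemma}

\pf
On $\Sigma_k$ we use the following quantities:
\begin{itemize}
\item the state $z^\flat\in\cZ_n$ of the first $n$ bodies;
\item the vector $\xi=x-\frac12(q_i+q_j)$, which is orthogonal to $q_j-q_i$;
\item the component $\eta$ of $\dot x-\frac12(\dot q_i+\dot q_j)$ orthogonal to $q_j-q_i$.
\end{itemize}
Both branches have energy $E$, and on both the remaining component of $\dot x$ is large and positive. Such a state is determined by $z^\flat$, $\Pi_k\xi$ and $\Pi_k\eta$.

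Apply Lemma \ref{enc} with $r_0=3r/4$. Each branch crosses $\Sigma_k$ once and transversally, so the crossing state is continuous on $\cX$. Below, $d,r,\nu,c,X_H$ are evaluated at $z_k$. Evaluating them at $z_{k+1}$ changes them only by $O(\e)$. Let $B_l\in\cZ_n$ be the state in which body $l$ has velocity $\hat d/m_l$ and all other entries vanish.

On the forward branch, $q_j-q_i=d+t\dot d+O(\e^2)$, and the crossing occurs at $t=\e r/(2c)+O(\e^{3/2})$. The velocity of body $i$ differs from that of the barycentre by $-\e^2v/\kappa=-\e c\,\hat d/m_i+O(\e^2)$. Hence
$$
z^\flat_+=z_k+\frac{\e r}{2c}X_H-\e c\,B_i+O(\e^{3/2}).
$$

Next, $\xi=y-\frac12(q_j-q_i)$. Up to $O(\e^{3/2})$, the components of these two terms orthogonal to $\hat d$ are $\frac{\e r}{2c}(\nu+\hat\alpha_k)$ and $-\frac{\e r}{4c}\nu$. The component of $\xi$ along $\hat d$ is $O(\e^2)$, because $\xi$ is orthogonal to $q_j-q_i$.

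Finally, the direction of $q_j-q_i$ at the crossing is $\hat d'=\hat d+\frac\e{2c}\nu+O(\e^{3/2})$. Therefore
$$
\dot x-\tfrac12(\dot q_i+\dot q_j)=Vu_k^+-\tfrac12\dot d+O(\sqrt\e)=\frac c\e\,\hat d'+\tfrac12\nu+\hat\alpha_k-\tfrac12\dot d+O(\sqrt\e).
$$
We obtain
$$
\xi_+=\frac{\e r}c\Big(\frac\nu4+\frac{\hat\alpha_k}2\Big)+O(\e^{3/2}),\qquad\eta_+=\hat\alpha_k+O(\sqrt\e).
$$

On the backward branch the crossing occurs at $t=-\e r/(2c)+O(\e^{3/2})$. There $\xi=y+\frac12(q_j-q_i)$ and $\hat d'=\hat d-\frac\e{2c}\nu+O(\e^{3/2})$. The same computation gives
\begin{gather*}
z^\flat_-=z_{k+1}-\frac{\e r}{2c}X_H-\e c\,B_j+O(\e^{3/2}),\\
\xi_-=\frac{\e r}c\Big(\frac\nu4-\frac{\hat\beta_k}2\Big)+O(\e^{3/2}),\qquad\eta_-=\hat\beta_k+O(\sqrt\e).
\end{gather*}
Since $B_j-B_i=(0,\nabla r_{a_k})$, the differences are
\begin{gather*}
z^\flat_+-z^\flat_-=z_k-z_{k+1}+\e Y_{a_k}(z_k)+O(\e^{3/2}),\\
\frac{2c}{\e r}\,\Pi_k(\xi_+-\xi_-)=\alpha_k+\beta_k+O(\sqrt\e),\qquad\Pi_k(\eta_+-\eta_-)=\alpha_k-\beta_k+O(\sqrt\e).
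\end{gather*}
Their vanishing is a system of the form \eqref{system}.
\qed

\subsection{The fixed point argument}

\noindent{\bf Proof of Theorem \ref{shadow}:}
Let $\Gamma=D\varphi(\zeta(0))$. Since $\varphi$ preserves $C$, the range of $\Gamma-{\bf 1}$ lies in $\ker dC(\zeta(0))$, which has codimension three. By non-degeneracy, $\Gamma-{\bf 1}$ maps $\cS$ isomorphically onto this kernel. Choose a complement $\cN$ of the kernel. Let $J:\cZ_n\to\cS$ be the linear map which inverts $\Gamma-{\bf 1}$ on the kernel and vanishes on $\cN$.

Given a point of $\cX$, evaluate $R_k,R_k',R_k''$ there. With these fixed values of $R_k$, let $\Psi_k(z)$ be the solution of \eqref{euler} starting at $z$. Define
$$
\tilde z_0=z_0-J\big(\Psi_{\bar k}(z_0)-z_0\big),\qquad\tilde z_k=\Psi_k(\tilde z_0),\qquad\tilde\alpha_k=R_k',\qquad\tilde\beta_k=R_k''.
$$
This map is continuous. Since $\Psi_{\bar k}=\varphi+o(1)$ uniformly,
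\begin{equation}\label{newton}
\tilde z_0-\zeta(0)=O(|z_0-\zeta(0)|^2)+o(1).
\end{equation}
Fix $\varrho_0$ so small that the quadratic term is at most $\frac12|z_0-\zeta(0)|$, and that solutions of \eqref{avg} starting within $\varrho_0$ of $\zeta(0)$ stay within $\varrho/2$ of $\zeta$. For small $\e$ our map then sends $\cX$ into itself. By Brouwer's theorem it has a fixed point.

At the fixed point \eqref{system} holds for all $k$. So the branches form a single collision-free solution, going from encounter $0$ to encounter $\bar k$. Moreover $z_{\bar k}-z_0\in\cN$.

These two encounters are with the same body, and their directions $u^\pm$ are the same smooth functions of $z_0$ and of $z_{\bar k}$ respectively. By \eqref{ints} and \eqref{kepler}, their total angular momenta are $C_\e(z_0)$ and $C_\e(z_{\bar k})$, for a single function $C_\e=C+O(\e^2)$ in $C^1$. The two values are equal, and $C_\e$ is injective along $\cN$ in a neighbourhood of $\zeta(0)$ independent of $\e$. By \eqref{newton}, $z_0\to\zeta(0)$, and hence also $z_{\bar k}\to\zeta(0)$. We conclude that $z_{\bar k}=z_0$. The two encounter states coincide, so the solution is periodic in the barycentric frame.

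It also follows that $z_k-\zeta(k\e)\to0$ uniformly. By Lemma \ref{match} and \eqref{freq}, encounter $k$ takes place at time $t(k\e)+o(1)$. Along both adjacent branches $z$ stays within $O(\e)$ of $z_k$. The true positions of the $n$ bodies differ from those in $z$ by $O(\e^2)$. Their velocities differ by $O(\e^2|v|)$, which is $O(\e)$ when $|y|\ge\sqrt\e$. By Lemma \ref{enc}, the remaining times form one interval of length $O(\e^{3/2})$ for each encounter.
\qed

\noindent{\bf Proof of Theorem \ref{main}:}
Take $Q$ from Proposition \ref{loop}, with accuracy $\delta/4$ on $[-T-1,T+1]$. For all small $\mu$, and all $\Omega$ close to $\Omega_*$, the first $N$ components of the motion in Proposition \ref{sat}(b) are $\delta/4$-close to $Q$ in $C^1$. By Proposition \ref{nondeg}, for a suitable such $\Omega$ this motion is the beginning of a generic non-degenerate closed orbit. We apply Theorem \ref{shadow} to it, with $\mu'=\e^2$ and $t(0)=t_0$. The exceptional times have measure $O(\sqrt\e)$. A shift of the time origin by $O(\sqrt\e)$ puts $t=0$ outside them. This gives (i) and (ii) for all small $\mu'$.
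\qed

\section{Motions that cannot be closed}\label{sec:nec}

The converse rests on an estimate for periodic solutions which does not deteriorate when some masses tend to zero.

\begin{lemma}\label{speed}
Let $q$ be a collision-free periodic solution of the $n$-body problem with total mass $M$. For a unit vector $e$ and $b\in\R$, put $W_b(t)=\sum_im_i\,(q_i(t)\cdot e-b)_+$. Then
$$
|W_b(t)-W_b(0)|\le(M^2+n^2)\,|t|^{2/3}\qquad\forall\,t\in\R .
$$
\end{lemma}

\pf
By time reversal and time translation, it suffices to bound $W_b(t_1)-W_b(0)$ from above for $t_1>0$. Put $x_i=q_i\cdot e-b$ and $\ell(t)=t_1^{2/3}+t_1^{-1/3}t$ for $t\ge0$. For a subset $S$ of the bodies, with total mass $m_S$, define
$$
\Phi_S(t)=\sum_{i\in S}m_ix_i(t)-\ell(t)\,m_S(M-m_S),\qquad\Phi=\max_S\Phi_S .
$$
Then $W_b-\ell M^2/4\le\Phi\le W_b$.

Suppose that $S$ gives the maximum at time $t$, and let $i\in S$, $j\notin S$. Comparison with $S\setminus\{i\}$ and with $S\cup\{j\}$ gives
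$$
x_i\ge\ell\,(M-2m_S+m_i),\qquad x_j\le\ell\,(M-2m_S-m_j).
$$
Thus $r_{ij}\ge\ell\,(m_i+m_j)$. The forces inside $S$ cancel in $\ddot\Phi_S$, and $\ell$ is affine. So at this time
$$
\ddot\Phi_S\ge-\sum_{i\in S,\ j\notin S}\frac{m_im_j}{\ell^2(m_i+m_j)^2}\ge-\frac{n^2}{16\,\ell^2}.
$$

Hence the continuous function $\Phi-\frac{n^2}{16}\,t_1^{2/3}\log\ell$ is touched from below, at every point, by a smooth function with non-negative second derivative at that point. It is therefore convex. It is bounded above on $[0,\infty)$ because $q$ is periodic, so it is non-increasing. Since $\ell(t_1)=2\ell(0)=2t_1^{2/3}$, we get
$$
W_b(t_1)\le\Phi(t_1)+\frac{M^2}2\,t_1^{2/3}\le W_b(0)+\Big(\frac{M^2}2+\frac{n^2}{16}\log2\Big)t_1^{2/3}.
$$
\qed

\noindent{\bf Proof of Theorem \ref{converse}:}
For $b<b'$ the function $\psi(x)=(x-b)_+-(x-b')_+$ is continuous and bounded. Apply Lemma \ref{speed} to $W_b$ and $W_{b'}$ for the approximating solutions, with $n=N+k$. Since $\psi$ is bounded, the contribution of the added bodies to $W_b-W_{b'}$ tends to zero with their masses, wherever they are. In the limit,
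$$
\Big|\sum_{i=1}^Nm_i\big[\psi(q_i(t)\cdot e)-\psi(q_i(0)\cdot e)\big]\Big|\le2(M^2+n^2)\,|t|^{2/3},
$$
where now $M=m_1+\dots+m_N$. Take $b=\max_iq_i(0)\cdot e$ and let $b'\to\infty$. We obtain
$$
m_i\,(q_i(t)\cdot e-b)_+\le2(M^2+n^2)\,|t|^{2/3}
$$
for every $i$ and every unit vector $e$. This is \eqref{growth}.
\qed

\section{Appendix: Proof of Lemma \ref{enc}}

We work on a time interval of length $O(\e)$ on which the messenger stays away from the other bodies, so that \eqref{eqs} holds. The estimates below keep it within $O(\sqrt\e)$ of the given segment, so this assumption persists up to time $r_0/V$. The estimate for $z$ follows directly from \eqref{eqs}.

Put $r=|y|$ and $h=|v|^2/2-\kappa/r$, and define $\ell$ and $A$ as functions of $(y,v)$ as in \eqref{kepler}. Initially $h=V^2/2$, $\ell=O(\e)$, $r>0$ and $\dot r=0$. By \eqref{eqs},
$$
\dot h=O(r|v|),\qquad\dot\ell=O(r^2),\qquad\dot A=O(r^2|v|).
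$$
As long as $V^2/4\le h\le V^2$, we have $r|v|=O(Vr+\sqrt r)$. So $h$ changes by $O(1)$, and these bounds on $h$ persist. Moreover
$$
\frac12\frac{d^2}{dt^2}r^2=2h+\frac\kappa r+O(r^2)\ge\frac{V^2}4 .
$$
Hence $r$ increases, there is no collision, and $r\ge Vt/2$. In particular $r$ reaches $\sqrt\e$ at a time $t_*=O(\e^{3/2})$.

On $[0,t_*]$ we have $r|v|=O(\e^{-1/2})$. Therefore $h$ changes by $O(\e)$, while $V\ell$ and $A$ change by $O(\e^{3/2})$. At time $t_*$ put $\omega=y/r$. We have $|v|^2=V^2+O(\e^{-1/2})$, and the component of $v$ orthogonal to $\omega$ has size $|\ell|/r=O(\sqrt\e)$. Thus $v=V\omega+O(\sqrt\e)$, and
$$
A(0)=V\omega\times\ell(0)-\kappa\omega+O(\e^{3/2}).
$$
Subtracting the expression \eqref{kepler} for $A(0)$ gives
$$
(\omega-u^+)\times V\ell(0)-\kappa\,(\omega-u^+)=O(\e^{3/2}).
$$
The operator on the left is skew-symmetric minus $\kappa{\bf 1}$, so its inverse has norm at most $1/\kappa$. Hence $\omega=u^++O(\e^{3/2})$, and
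$$
y(t_*)=\sqrt\e\,u^++O(\e^2),\qquad v(t_*)=Vu^++O(\sqrt\e).
$$

For $t\ge t_*$ we have $r\ge\max\{\sqrt\e,Vt/2\}$. The integral of $|\dot v|\le\kappa/r^2+O(1)$ over these times is therefore $O(\sqrt\e)$. So $v=Vu^++O(\sqrt\e)$ throughout. Integrating once more gives $y=Vt'u^++O(\e^{3/2})$, with $t'=t-t_*+\sqrt\e/V$. No lower bound on $|\ell(0)|$ has been used. The statement for negative times follows by time reversal.
\qed

\section*{References}

\footnotesize
\parindent=0pt
\parskip=3pt

[AC] Albouy, A.; Chenciner, A.: {\sl Le probl\`eme des $n$ corps et les distances mutuelles}, Invent. Math. 131 (1998), 151--184.

[AI] Asaoka, M.; Irie, K.: {\sl A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal. 26 (2016), 1245--1254.

[BBV] Berti, M.; Biasco, L.; Valdinoci, E.: {\sl Periodic orbits close to elliptic tori and applications to the three-body problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 87--138; arXiv:math/0304103.

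[BC] Biasco, L.; Coglitore, F.: {\sl Periodic orbits accumulating onto elliptic tori for the $(N+1)$-body problem}, Celestial Mech. Dynam. Astronom. 101 (2008), 349--373.

[BL] Birkhoff, G. D.; Lewis, D. C.: {\sl On the periodic motions near a given periodic motion of a dynamical system}, Ann. Mat. Pura Appl. 12 (1933), 117--133.

[Bo] Bolotin, S.: {\sl Degenerate billiards in celestial mechanics}, arXiv:1612.08907.

[BM] Bolotin, S.; MacKay, R. S.: {\sl Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. 77 (2000), 49--75.

[BDG] Br\"annstr\"om, N.; De Simone, E.; Gelfreich, V.: {\sl Geometric shadowing in slow-fast Hamiltonian systems}, arXiv:0905.3087.

[BG] Br\"annstr\"om, N.; Gelfreich, V.: {\sl Drift of slow variables in slow-fast Hamiltonian systems}, arXiv:0710.1576.

[CZ] Conley, C.; Zehnder, E.: {\sl An index theory for periodic solutions of a Hamiltonian system}, Lecture Notes in Math. 1007, Springer, 1983, 132--145.

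[C] Contreras, G.: {\sl Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. 172 (2010), 761--808.

[D] Derezi\'nski, J.: {\sl Large time behavior of classical $N$-body systems}, Comm. Math. Phys. 148 (1992), 503--520.

[DGH] Duval, C.; Gibbons, G.; Horv\'athy, P.: {\sl Celestial mechanics, conformal structures, and gravitational waves}, Phys. Rev. D 43 (1991), 3907--3922.

[GM] Garrido, M.; Mart\'{\i}n, P.: {\sl Universal dynamics in a family of celestial mechanics models}, arXiv:2610.09966.

[GL] G\'omez, G.; Llibre, J.: {\sl A note on a conjecture of Poincar\'e}, Celestial Mech. 24 (1981), 335--343.

[Gr] Graf, G. M.: {\sl Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990), 73--101.

[He] Herman, M.: {\sl Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies}, C. R. Acad. Sci. Paris 312 (1991), 989--994.

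[Hu] Hutchings, M.: {\sl Elementary spectral invariants and three-dimensional Reeb dynamics}, arXiv:2605.12958.

[I] Irie, K.: {\sl Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015), 357--363.

[K] Knauf, A.: {\sl The $n$-centre problem of celestial mechanics for large energies}, J. Eur. Math. Soc. 4 (2002), 1--114.

[MS] Marchal, C.; Saari, D. G.: {\sl On the final evolution of the $n$-body problem}, J. Differential Equations 20 (1976), 150--186.

[P] Poincar\'e, H.: {\sl Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, Gauthier-Villars, Paris, 1892.

[PR] Pugh, C.; Robinson, C.: {\sl The $C^1$ closing lemma, including Hamiltonians}, Ergodic Theory Dynam. Systems 3 (1983), 261--313.

[X] Xia, Z.: {\sl The existence of noncollision singularities in Newtonian systems}, Ann. of Math. 135 (1992), 411--468.

[Y] Yu, X.: {\sl On periodic orbits of the planar $N$-body problem}, arXiv:2003.03208.

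\end{document}
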